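\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\dd}{\mathfrak d}
\allowdisplaybreaks

\begin{document}

\title[Partial regularity for compressible Navier-Stokes equations]{Partial regularity of large solutions of compressible Navier-Stokes equations with vacuum: smoothness along almost every particle path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the isentropic compressible Navier-Stokes equations with constant viscosities, for adiabatic exponents $\gamma>3/2$ in two dimensions and $\gamma>3$ in three dimensions. We prove that every suitable weak solution with smooth initial data, of any size and possibly with vacuum, is $C^\infty$ outside a closed set which carries no mass at any time. In particular, almost every fluid particle never meets a singularity. On the torus, we construct suitable weak solutions for all data of finite energy. The proof rests on a regularity criterion in thin material tubes whose threshold does not degenerate as the radius of the tube tends to zero.
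\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the isentropic compressible Navier-Stokes equations
\begin{align}
\partial_t\rho+\dv(\rho u)&=0,\label{rho}\\
\partial_t(\rho u)+\dv(\rho u\otimes u)-Lu+\nabla p&=0,\label{mom}
\end{align}
in $\Omega\times(0,\infty)$, where $\Omega$ is $\mathbb T^2$, $\mathbb T^3$ or $\mathbb R^3$, of dimension $d$. Here $\rho\geq0$ is the density, $u$ is the velocity, $p=p(\rho)=\rho^\gamma$ is the pressure, and
$$Lu=\dv\mathbb S(u),\qquad \mathbb S(u)=\mu\nabla u+(\mu+\lambda)(\dv u)I.$$
The constant viscosities satisfy $\mu>0$ and $2\mu+d\lambda\geq0$. We assume that
\begin{equation}\label{gamma}
\gamma>\tfrac32\quad\text{if }d=2,\qquad\qquad\gamma>3\quad\text{if }d=3.
\end{equation}

For small data, global regular solutions were obtained near a constant state in \cite{MN,Hoff,Dan}, and in the presence of vacuum in \cite{HLX}. Li \cite{Li} showed, for the heat conductive system, that the smallness can be placed on a single scaling invariant quantity. Results of this type for \eqref{rho}--\eqref{mom} can be found in \cite{Wen,XZ,WW}. Smallness cannot be dropped in general. Smooth three-dimensional flows may implode in finite time \cite{MRRS,BCG}, and the same has recently been shown with heat conduction \cite{GH}.

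For large data, one has the global weak solutions of Lions \cite{Lions} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP}. They agree with the classical solution during its lifespan \cite{Ger,FJN}. Their smoothness at later times is a basic open problem, even in two dimensions. Results on higher regularity hold for a short time \cite{Des}, under an extra bound on the density \cite{Has}, for large bulk viscosity \cite{DM}, or under symmetry \cite{HJ}. For incompressible flows, by contrast, the theory of Scheffer \cite{Sch} and Caffarelli--Kohn--Nirenberg \cite{CKN} shows that suitable weak solutions are smooth in space off a small closed set. Robinson and Sadowski \cite{RS} deduced that almost every particle avoids this set.

Our aim is to prove a compressible counterpart of these results. To our knowledge, no theorem giving local classical smoothness of large weak solutions of \eqref{rho}--\eqref{mom}, without symmetry, was available.

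We first fix some notation. We write $\|\cdot\|_s$ for the norm of $L^s$ in space, $L^aX$ for $L^a(0,T;X)$, and $B_r$ for the ball of radius $r$ about the origin. Suprema are essential suprema. Put $P(\rho)=\rho^\gamma/(\gamma-1)$ and $E=\frac12\rho|u|^2+P(\rho)$. The initial data always satisfy
\begin{equation}\label{data}
0\leq\rho_0\in L^1\cap L^\gamma,\qquad\rho_0\not\equiv0,\qquad\sqrt{\rho_0}u_0\in L^2.
\end{equation}

\begin{definition}\label{def}
A pair $(\rho,u)$ is a suitable weak solution if the following hold.

(a) For every $T<\infty$,
$$\rho\in C([0,T];L^1),\quad E\in L^\infty L^1,\quad u\in L^2H^1_{loc},\quad\nabla u\in L^2L^2,\quad p\in L^{4/3}L^{4/3}_{loc},$$
and \eqref{rho}--\eqref{mom} hold in distributions, with initial values $\rho_0$ and $\rho_0u_0$.

(b) There are a Radon measure $\dd\geq0$ and a vector Radon measure $J$ on $\Omega\times[0,\infty)$ such that
\begin{equation}\label{LEI}
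\partial_tE+\dv\big((E+p)u-u\cdot\mathbb S(u)+J\big)+\mathbb S(u):\nabla u+\dd\leq0
\end{equation}
in distributions, with initial value $\frac12\rho_0|u_0|^2+P(\rho_0)$.

(c) There is a constant $C_0$ with the following property. Let $0<\ell<\frac18$ and $\kappa>0$. Let $\mathcal K$ be compact and $\mathcal O$ open in $\Omega\times[0,\infty)$, with $(x+\overline{B_{2\ell}})\times\{t\}\subset\mathcal O$ for all $(x,t)\in\mathcal K$. If $|\{x:(x,t)\in\mathcal O,\ \rho(x,t)\leq\kappa\}|\leq\ell^d$ for a.e.\ $t$, then
\begin{equation}\label{defect}
|J|(\mathcal K)\leq C_0\,\ell\,\dd(\mathcal O).
\end{equation}
\end{definition}

The usual local energy inequality is the case $J=0$, $\dd=0$, in which (c) is automatic. We allow the two defects because approximate velocities need not converge strongly in the vacuum. Condition (c) is what Poincar\'e's inequality gives for them.

Let $\mathcal R$ be the set of points of $\Omega\times[0,\infty)$ near which $(\rho,u)$ agrees a.e.\ with a $C^\infty$ pair with positive density. This set is relatively open. Our main results are the following.

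\begin{theorem}\label{thm}
Assume \eqref{gamma} and \eqref{data}, and let $(\rho,u)$ be a suitable weak solution. Let $U_0\subset\Omega$ be an open set on which $\rho_0,u_0$ are $C^\infty$ and $\rho_0>0$.

Then, for every $T>0$, there is an open set $U_T\subset U_0$ with $|U_0\setminus U_T|=0$ such that, for each $a\in U_T$, the problem
$$\partial_tX(a,t)=u(X(a,t),t),\qquad X(a,0)=a,$$
has a classical solution on $[0,T]$ whose graph lies in $\mathcal R$.

In particular, if $\rho_0=0$ a.e.\ outside $U_0$, then
\begin{equation}\label{nomass}
\int_{\{x:\,(x,t)\notin\mathcal R\}}\rho(x,t)\,dx=0\qquad\text{for every }t\geq0.
\end{equation}
\end{theorem}

\begin{theorem}\label{thmex}
Assume \eqref{gamma} and let $\Omega=\mathbb T^d$. Then a suitable weak solution exists for all initial data satisfying \eqref{data}.
\end{theorem}

\begin{remark}
(i) For smooth data, \eqref{nomass} applies with $U_0=\{\rho_0>0\}$. At every time, the region occupied by the gas is then open up to a null set, and the flow is classical there. No smallness, symmetry, compatibility condition, or bound on the density is required.

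(ii) Let the data on the torus be smooth with $\rho_0>0$. By weak-strong uniqueness \cite{FJN}, the two theorems continue the classical solution past any blow-up time, and the continuation is smooth off a closed set of zero mass. At any time at which $\rho>0$ a.e., this set is also Lebesgue null.

(iii) We do not exclude the formation of vacuum, and we do not estimate the dimension of $U_0\setminus U_T$. The heat conductive system is not covered. Neither is the range $\gamma\leq3$ in three dimensions, which contains the implosions of \cite{MRRS,BCG}. There the energy bounds alone do not make the flux $\rho|u|^2u$ in \eqref{LEI} integrable.
\end{remark}

The main difficulty, compared with \cite{CKN}, is that the density is not smoothed by the equations. Its regularity at a point depends on the whole past of the particle located there. The density may also vanish or be very large on tiny sets, so that \eqref{mom} is not uniformly parabolic. We therefore replace parabolic cylinders by tubes of small radius $r$ and fixed duration around a particle path. After magnification, the inertial terms carry the factor $\eps=r^2$. We show that the solution is smooth in such a tube if it is smooth at the initial time of the tube and a quantity $\mathscr N$ is small, with a threshold independent of $\eps$; see Proposition \ref{criterion}. Lebesgue's differentiation theorem then supplies this smallness along almost every path, whatever the size of the data.

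The key step is Proposition \ref{improve}. Suppose that the weak solution is within relative energy $\E$ of a smooth flow in a tube. Cutting off their difference produces source terms near the boundary of the tube. These sources have one more derivative than the energy estimate requires, so they can be mollified at a small cost. We drive a new smooth flow with the mollified sources, and show that it is much closer to the weak solution in a slightly thinner tube. The iteration converges faster than any geometric sequence, and it identifies the weak solution with a smooth flow.

Several ingredients are borrowed. The relative energy is that of \cite{Ger,FJN}. The pressure is estimated by applying an inverse divergence to a power of the density, as in \cite{Lions,FNP,Li}. Magnification along trajectories was used for incompressible flows by Vasseur \cite{Vas}, and local comparison with a smooth solution near the initial time by Jia and \v Sver\'ak \cite{JS}.

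By \eqref{gamma}, we can fix $q$, with $q=6$ if $d=3$ and $6\leq q<\infty$ if $d=2$, such that
\begin{equation}\label{q}
\frac1\gamma+\frac2q<\frac23,\qquad\text{and hence}\qquad\frac1\gamma+\frac4q<1.
\end{equation}
Locally, $H^1\subset L^q$. Since $4\gamma/3>2$, the density of a suitable weak solution is locally square integrable in space-time. It is therefore a renormalized solution of \eqref{rho} \cite{DL}. The letter $C$ denotes positive constants which may change between occurrences.

\section{A priori estimates}

In this section we fix $K\geq1$, $\bar\rho\in[1/K,K]$, $\eps\in(0,1]$, $T\in(0,1]$ and $b\in L^2(0,T;\mathbb R^d)$. We consider a suitable weak solution, on $Q=B_2\times[0,T)$, of
\begin{equation}\label{scaled}
\begin{gathered}
\partial_t\rho+\dv(\rho u)=0,\\
\eps\big(\partial_t(\rho u)+\dv(\rho u\otimes u)\big)-Lu+\nabla p+\rho b=0,
\end{gathered}
\end{equation}
with initial values $(\rho^0,u^0)\in C^\infty(B_2)$. This means that Definition \ref{def} holds on $Q$, with $E=\frac\eps2\rho|u|^2+P(\rho)$ and with $\rho b\cdot u$ added to the left side of \eqref{LEI}. Unless stated otherwise, constants depend only on $K,C_0,d,\gamma,\mu,\lambda$.

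Set $H(\rho|\varrho)=P(\rho)-P(\varrho)-P'(\varrho)(\rho-\varrho)$. For $\rho\geq0$ and $\frac1{2K}\leq\varrho\leq2K$,
\begin{equation}\label{Hsize}
H(\rho|\varrho)\ \text{ is comparable to }\
\begin{cases}|\rho-\varrho|^2,&|\rho-\varrho|\leq1,\\|\rho-\varrho|^\gamma,&|\rho-\varrho|\geq1.\end{cases}
\end{equation}
Define
\begin{align*}
\mathscr N={}&T+\|b\|_{L^2}^2+\|\rho^0-\bar\rho\|_{H^3(B_2)}^2+\eps\|u^0\|_{H^3(B_2)}^2+\dd(Q)\\
&+\sup_t\int_{B_2}\big(\eps\rho|u|^2+H(\rho|\bar\rho)\big)dx+\iint_Q\big(|u|^2+|\nabla u|^2+p^{4/3}\big)dxdt.
\end{align*}
We assume throughout the section that $\mathscr N\leq1$.

\subsection{Comparison flows}

Regard $B_2$ as a subset of the torus $\mathbb T=\mathbb R^d/(8\mathbb Z)^d$. Fix a smooth $\zeta\geq0$ on $\mathbb T$, with $\zeta=0$ on $B_2$ and $\zeta\not\equiv0$. The symmetric form
$$\mathfrak a(y,y')=\int_{\mathbb T}\big(\mathbb S(y):\nabla y'+\zeta y\cdot y'\big)dx$$
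is coercive on $H^1(\mathbb T)$. Fix $\chi_*\in C_c^\infty(B_2)$ with $\chi_*=1$ on $B_1$. For given sources $F,G$, consider on $\mathbb T\times(0,T)$ the problem
\begin{equation}\label{comp}
\begin{gathered}
\partial_t\varrho+\dv(\varrho v)=G,\\
\eps\varrho(\partial_tv+v\cdot\nabla v)-Lv+\zeta v+\nabla p(\varrho)+\varrho b=F,\\
(\varrho,v)|_{t=0}=(\bar\rho+\chi_*(\rho^0-\bar\rho),\chi_*u^0).
\end{gathered}
\end{equation}
For $m\geq1$, put
\begin{gather*}
[v]_m=\sqrt\eps\|v\|_{L^\infty H^m}+\|v\|_{L^2H^{m+1}}+\eps\|\partial_tv\|_{L^2H^{m-1}},\\
\|(s,v)\|_{X_m}=\|s\|_{L^\infty H^m}+[v]_m,\qquad\|(F,G)\|_{Y_m}=\|F\|_{L^2H^{m-1}}+\|G\|_{L^2H^m}.
\end{gather*}

\begin{proposition}\label{smooth}
There is $\eta_1>0$ such that, if
\begin{equation}\label{small}
\mathfrak n:=\mathscr N^{1/2}+\|(F,G)\|_{Y_3}\leq\eta_1,
\end{equation}
then \eqref{comp} has a unique solution with $\|(\varrho-\bar\rho,v)\|_{X_3}\leq C\mathfrak n$. Two such solutions satisfy
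\begin{equation}\label{lip}
\|(\varrho^+-\varrho,v^+-v)\|_{X_1}\leq C\|(F^+-F,G^+-G)\|_{Y_1}.
\end{equation}
If moreover $(F,G)\in Y_m$ for all $m$, then $\varrho,v\in L^\infty H^m$ for all $m$.
\end{proposition}

\begin{proof}
The operator $-L+\zeta$ is elliptic, self-adjoint and positive. Testing the equation $\eps\bar\rho\,\partial_tv-Lv+\zeta v=\Theta$ with $(-L+\zeta)^mv$ gives
$$[v]_m\leq C_m\big(\sqrt\eps\|v(0)\|_{H^m}+\|\Theta\|_{L^2H^{m-1}}\big).$$
Given $\tilde v$ with $[\tilde v]_3\leq M\leq1$, solve the first equation of \eqref{comp} with velocity $\tilde v$. Then solve the linear equation above with
$$\Theta=F-\varrho b-\nabla p(\varrho)-\eps(\varrho-\bar\rho)\partial_t\tilde v-\eps\varrho\,\tilde v\cdot\nabla\tilde v.$$
The transport estimate and the algebra property of $H^2$ yield
$$\|\varrho-\bar\rho\|_{L^\infty H^3}\leq C(\mathfrak n+\sqrt TM),\qquad[v]_3\leq C(\mathfrak n+\sqrt TM+M^2).$$
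For two choices of $(\tilde v,F,G)$, the same estimates with $m=1$ give
\begin{align*}
\|\varrho^+-\varrho\|_{L^\infty H^1}&\leq C\sqrt T[\tilde v^+-\tilde v]_1+C\|G^+-G\|_{L^2H^1},\\
[v^+-v]_1&\leq C\|\varrho^+-\varrho\|_{L^\infty H^1}+C(\mathfrak n+M)[\tilde v^+-\tilde v]_1+C\|F^+-F\|_{L^2L^2}.
\end{align*}
Take $M=2C\mathfrak n$ and recall that $\sqrt T\leq\eta_1$. For small $\eta_1$, the map $\tilde v\mapsto v$ preserves the ball $[\tilde v]_3\leq M$ and is a contraction in $[\,\cdot\,]_1$. The ball is complete for this norm. This proves existence, uniqueness and \eqref{lip}.

The last assertion is the usual persistence of regularity. For fixed $\eps$ and $m\geq4$, divide the second equation by $\eps\varrho$ and use Moser's commutator estimates. For $y=1+\|(\varrho,v)\|_{H^m}^2$, one obtains
$$y'\leq C_{m,\eps}\big(1+|b|^2+\|v\|_{H^4}^2+\|(F,G)\|_{H^m}^2\big)y,$$
and the coefficient is integrable on $(0,T)$.
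\end{proof}

For such a solution, let $\Phi_t$ be the flow of $v$, and let $\Lambda(x,t)$ be the distance from $\Phi_t^{-1}(x)$ to the origin. Write $D=\partial_t+v\cdot\nabla$, so that $D\Lambda=0$. Since $H^4\subset C^2$, the maps $\Phi_t^{-1}$ are bounded in $C^2$. Decreasing $\eta_1$, we may assume that
$$\tfrac12\bar\rho\leq\varrho\leq2\bar\rho,\qquad|\nabla\Lambda|\leq2,\qquad\big|\Lambda-|x|\big|\leq\tfrac14.$$
For $\frac34\leq R\leq1$, the tube $\mathcal T=\{\Lambda<R,\ 0\leq t<T\}$ therefore satisfies
\begin{equation}\label{contain}
B_{1/2}\times[0,T)\subset\mathcal T\subset Q.
\end{equation}
We call $(\varrho,v)$ a \emph{comparison flow of radius $R$} if $F$ and $G$ vanish on $\mathcal T$. In that case we put
\begin{gather*}
w=u-v,\quad\sigma=\rho-\varrho,\quad H=H(\rho|\varrho),\quad e=\tfrac\eps2\rho|w|^2+H,\\
\pi=p(\rho)-p(\varrho)=p'(\varrho)\sigma+(\gamma-1)H,\\
a=\eps Dv+b,\qquad A=a+\nabla P'(\varrho),\qquad c=P''(\varrho)=p'(\varrho)/\varrho.
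\end{gather*}
The functions $a,A,\nabla v,G$ are bounded in $L^2L^\infty$, and $\varrho,\sqrt\eps v$ are bounded in $L^\infty W^{1,\infty}$. With $\mathcal T_t$ denoting the time slices of $\mathcal T$, the \emph{excess} is
$$\operatorname{Ex}(\varrho,v;R)=\sup_t\int_{\mathcal T_t}e\,dx+\iint_{\mathcal T}\big(|w|^2+|\nabla w|^2\big)dxdt+\dd(\mathcal T).$$

\subsection{Energy inequalities}

Let $(\varrho,v)$ be a comparison flow of radius $R$. Subtracting \eqref{comp} from \eqref{scaled}, we obtain on $\mathcal T$
\begin{gather}
\partial_t\sigma+\dv(\sigma v+\rho w)=0,\label{C}\\
\eps\big(\partial_t(\rho w)+\dv(\rho w\otimes u)\big)-Lw+\nabla\pi+\eps\rho w\cdot\nabla v+\sigma a=0.\label{M}
\end{gather}
Next, add to the energy inequality the momentum equation multiplied by $-v$ and the continuity equation multiplied by $\frac\eps2|v|^2-P'(\varrho)$. Using \eqref{comp} and $H=P(\rho)-\rho P'(\varrho)+p(\varrho)$, we get
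\begin{multline}\label{E}
\partial_te+\dv\big(eu+\pi w-w\cdot\mathbb S(w)+J\big)+\mathbb S(w):\nabla w+\dd\\
\leq-\eps\rho(w\cdot\nabla v)\cdot w-\sigma A\cdot w-(\gamma-1)H\dv v.
\end{multline}
These three relations hold with zero initial values.

Let $0<h\leq\frac1{40}$ and let $\E\in(0,1]$ be an upper bound for the excess. In this subsection, $\alpha\lesssim\beta$ means $\alpha\leq Ch^{-n}\beta$ for a fixed integer $n$. Choose smooth functions $\chi_1,\chi$ of $\Lambda$, with values in $[0,1]$, such that
\begin{align*}
\chi_1&=1\text{ on }\{\Lambda\leq R-2h\},&\supp\chi_1&\subset\{\Lambda\leq R-h\},\\
\chi&=1\text{ on }\{\Lambda\leq R-3h\},&\supp\chi&\subset\{\Lambda\leq R-2h\}.
\end{align*}
They satisfy $D\chi_1=D\chi=0$, and their space derivatives of order $j\leq2$ are $O(h^{-j})$. To take Lebesgue norms over $\mathbb T$, we set $w,\sigma,H,\pi$ equal to zero, and $\rho$ equal to $\varrho$, outside $\{\Lambda\leq R-h\}$. By \eqref{Hsize} and the Sobolev inequality,
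\begin{equation}\label{basic}
\|w\|_{L^2L^q}+\|\sigma\|_{L^\infty L^{3/2}}\lesssim\E^{1/2},\qquad\|\rho\|_{L^\infty L^\gamma}\lesssim1.
\end{equation}

We first show that the convective flux in \eqref{E} is superlinear in the excess.

\begin{proposition}\label{flux}
It holds that $\displaystyle\iint_{\supp\chi}e|w|\,dxdt\lesssim\E^{7/6}$.
\end{proposition}

\begin{proof}
By \eqref{q} and \eqref{basic},
$$\eps\iint\rho|w|^3\leq C\|\sqrt{\eps\rho}\,w\|_{L^\infty L^2}\|\rho\|_{L^\infty L^\gamma}^{1/2}\|w\|_{L^2L^q}^2\lesssim\E^{3/2}.$$
For the potential part, we use the interpolation inequality
\begin{equation}\label{interp}
\|f\|_{6/5}^2\leq\|f\|_1^{2/3}\int|f|^{4/3}dx.
\end{equation}
Since $\mathscr N\leq1$, it gives the preliminary bound $\|H\|_{L^2L^{6/5}}+\|\pi\|_{L^2L^{6/5}}\lesssim\E^{1/3}$.

To improve this bound, let $B=B(\rho)=(\rho^{\gamma/3}-(4K)^{\gamma/3})_+$. Then
$$B+|\rho B'|\leq CH^{1/3},\qquad\pi B\geq0,\qquad H^{4/3}\leq C(H+\pi B).$$
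Put $V=-\nabla(1-\Delta)^{-1}(\chi_1B)$ and $\varphi=\chi_1V$. We have
$$\|V\|_{L^\infty W^{1,3}}+\|\dv\varphi-\chi_1^2B\|_{L^\infty L^6}\lesssim\E^{1/3}.$$
The renormalized continuity equation reads
$$\partial_t(\chi_1B)=-\dv(\chi_1Bu)+Bw\cdot\nabla\chi_1-\chi_1(\rho B'-B)\dv u.$$
Let $\frac1l=\frac13+\frac1q$. Since $W^{1,6/5}\subset L^l$ and $\|u\|_{L^2H^1(B_2)}\leq1$, it follows that
$$\|\partial_t\varphi\|_{L^2L^l}+\|u\cdot\nabla\varphi\|_{L^2L^l}\lesssim\E^{1/3}.$$
By \eqref{q}, $\|\rho w\|_{L^2L^{l'}}\lesssim\E^{1/2}$. Also, $\pi\in L^{4/3}L^{4/3}$ and $\nabla\varphi\in L^4L^4$. Hence, by density, $\varphi$ is an admissible test function in \eqref{M}. For almost all $t_1<t_2$,
\begin{align*}
\int_{t_1}^{t_2}\!\!\int\pi\dv\varphi={}&\Big[\eps\int\rho w\cdot\varphi\Big]_{t_1}^{t_2}-\eps\int_{t_1}^{t_2}\!\!\int\rho w\cdot(\partial_t\varphi+u\cdot\nabla\varphi)\\
&+\int_{t_1}^{t_2}\!\!\int\big(\mathbb S(w):\nabla\varphi+(\eps\rho w\cdot\nabla v+\sigma a)\cdot\varphi\big).
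\end{align*}
Each term on the right is $\lesssim\E^{1/2}\E^{1/3}$. The left side differs from the integral of $\chi_1^2\pi B$ by $\lesssim\E^{2/3}$. Thus $\iint_{\supp\chi}H^{4/3}\lesssim\E^{2/3}$. By \eqref{interp}, the $L^2L^{6/5}$ norm of $H$ on $\supp\chi$ is $\lesssim\E^{2/3}$. Together with \eqref{basic}, this proves the claim.
\end{proof}

The next proposition is the core of the paper.

\begin{proposition}\label{improve}
There are constants $C_*\geq1$ and $N\geq2$ with the following property. Assume that
$$R-5h\geq\tfrac34,\qquad0<\delta\leq\tfrac h2,\qquad C_*h^{-N}\E^{1/8}\leq1.$$
Then there are $f_\delta,g_\delta$ with
\begin{equation}\label{source}
\|(f_\delta,g_\delta)\|_{Y_m}\leq C_mh^{-2}\delta^{1-m}\E^{1/2},\qquad m\geq1,
\end{equation}
for which the following holds. If $(F+f_\delta,G+g_\delta)$ satisfies \eqref{small}, then the corresponding solution $(\varrho^+,v^+)$ is a comparison flow of radius $R-5h$, and
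\begin{equation}\label{gain}
\operatorname{Ex}(\varrho^+,v^+;R-5h)\leq C_*h^{-N}\big(\delta^2+\E^{1/8}\big)\E.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The new flow.} Split $\sigma=\sigma_1+\sigma_2$ and $H=H_1+H_2$, where the index $1$ denotes restriction to $\{|\sigma|\leq\E^{1/8}\}$. By \eqref{Hsize} and Taylor's formula,
\begin{equation}\label{split}
\|\sigma_1\|_{L^\infty L^2}\leq C\E^{1/2},\quad\|\sigma_2\|_{L^\infty L^{6/5}}\leq C\E^{3/4},\quad\|H_1-\tfrac c2\sigma_1^2\|_{L^\infty L^1}\leq C\E^{9/8}.
\end{equation}
Define
$$f=\chi Lw-L(\chi w)+p'(\varrho)\sigma_1\nabla\chi,\qquad g=\varrho w\cdot\nabla\chi.$$
The commutator in $f$ is of first order, so $\|(f,g)\|_{Y_1}\leq Ch^{-2}\E^{1/2}$. Let $f_\delta,g_\delta$ be their mollifications in space at scale $\delta$. They satisfy \eqref{source} and vanish on $\{\Lambda<R-4h\}$. Moreover,
\begin{equation}\label{moll}
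\|f-f_\delta\|_{L^2H^{-1}}+\|g-g_\delta\|_{L^2L^2}\lesssim\delta\E^{1/2}.
\end{equation}

Put $\varsigma=\varrho^+-\varrho$ and $\xi=v^+-v$. By \eqref{lip} and interpolation with the $X_3$ bound,
\begin{equation}\label{diff}
\|(\varsigma,\xi)\|_{X_1}\lesssim\E^{1/2},\qquad\|(\varsigma,\xi)\|_{X_2}\lesssim\E^{1/4}.
\end{equation}
The second norm controls $\varsigma$ in $L^\infty W^{1,6}$, $\xi$ in $L^2W^{1,\infty}$, $\sqrt\eps\xi$ in $L^\infty L^\infty$, and $\eps D\xi$ in $L^2L^6$. In particular, $|\Lambda^+-\Lambda|\leq2\|\xi\|_{L^1L^\infty}\leq h$ if $C_*$ and $N$ are large. The tube $\{\Lambda^+<R-5h\}$ therefore lies in $\{\Lambda<R-4h\}$, where the new sources vanish and $\chi=1$.

The difference satisfies, on the whole torus,
\begin{gather}
\partial_t\varsigma+\dv(\varsigma v+\varrho\xi)=g_\delta+g_*,\label{C'}\\
\eps\varrho D\xi-L\xi+\zeta\xi+\nabla(p'(\varrho)\varsigma)+\eps\varrho\xi\cdot\nabla v+\varsigma a=f_\delta+f_*,\label{M'}
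\end{gather}
where $g_*=-\dv(\varsigma\xi)$ and
$$f_*=-\eps\varsigma(D\xi+\xi\cdot\nabla v^+)-\eps\varrho\xi\cdot\nabla\xi-(\gamma-1)\nabla H(\varrho^+|\varrho).$$
It follows from \eqref{diff} and \eqref{C'} that
\begin{equation}\label{quad}
\|(f_*,g_*)\|_{L^2L^2}\lesssim\E^{3/4},\qquad\|D(c\varsigma)\|_{L^2L^6}\lesssim\E^{1/2}.
\end{equation}

\emph{Step 2. Three energy relations.} For pairs $z=(s,y)$ and $z'=(s',y')$ consisting of a scalar function and a vector field, set
\begin{gather*}
\mathcal B(z,z')=\mathfrak a(y,y')+\int\Big(\eps\rho(y\cdot\nabla v)\cdot y'+sA\cdot y'+\frac{\gamma-1}2c\,ss'\dv v\Big)dx,\\
\mathcal F(z)=\int(f\cdot y+cgs)\,dx,\qquad\mathcal F_\delta(z)=\int(f_\delta\cdot y+cg_\delta s)\,dx.
\end{gather*}
Let $z_1=(\chi\sigma_1,\chi w)$ and $z_2=(\varsigma,\xi)$. We write $\simeq$ and $\preceq$ for $=$ and $\leq$ up to a measure in time of total variation $\lesssim\E^{9/8}$. Let $\dd_\chi$ be the time marginal of $\chi^2\dd$. We claim that
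\begin{align}
\frac d{dt}\int\chi^2e+\dd_\chi&\preceq-\mathcal B(z_1,z_1)+\mathcal F(z_1)-(\gamma-1)\int\chi^2H_2\dv v,\label{I1}\\
\frac d{dt}\int\chi(\eps\rho w\cdot\xi+c\sigma\varsigma)&\simeq-\mathcal B(z_1,z_2)-\mathcal B(z_2,z_1)+\mathcal F(z_2)+\mathcal F_\delta(z_1),\label{I2}\\
\frac d{dt}\int\frac{\eps\varrho|\xi|^2+c\varsigma^2}2&\simeq-\mathcal B(z_2,z_2)+\mathcal F_\delta(z_2)+\int\frac G2\big(\eps|\xi|^2+P'''(\varrho)\varsigma^2\big).\label{I3}
\end{align}
By \eqref{basic}, \eqref{split}, \eqref{diff} and \eqref{quad}, the following four kinds of products have space-time integral $\lesssim\E^{5/4}$ and may be discarded:
\begin{itemize}
\item[(A)] $e$ times a function of size $\E^{1/4}$ in $L^2L^\infty$;
\item[(B)] $\sigma_2$ times a function of size $\E^{1/2}$ in $L^1L^6$;
\item[(C)] $\sigma$ times two functions of sizes $\E^{1/2}$ and $\E^{1/4}$ in $L^2L^6$;\item[(D)] $f_*$ or $g_*$ times a function of size $\E^{1/2}$ in $L^2L^2$.
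\end{itemize}
Since $\zeta\chi=0$, we also have, for $y\in H^1(\mathbb T)$,
\begin{equation}\label{commute}
\int\big(-\mathbb S(w):\nabla(\chi y)+p'(\varrho)\sigma_1y\cdot\nabla\chi\big)=-\mathfrak a(\chi w,y)+\int f\cdot y.
\end{equation}

To prove \eqref{I1}, test \eqref{E} with $\chi^2$. Consider first the defect. We have $|\{\rho\leq\bar\rho/4\}\cap\mathcal T_t|\leq C\E$. Hence \eqref{defect} applies with $\mathcal O=\mathcal T$ and $\ell=\E^{1/4}$, and gives $|J|(\supp\chi)\leq C\E^{5/4}$. Since $D\chi=0$, the other inviscid fluxes contribute $\int(e+\pi)w\cdot\nabla\chi^2$. By Proposition \ref{flux} and (B),
$$\int(e+\pi)w\cdot\nabla\chi^2\simeq\int p'(\varrho)\sigma_1\chi w\cdot\nabla\chi+\int cg\,\chi\sigma_1.$$
Now use \eqref{commute} with $y=\chi w$. On the right side of \eqref{E}, replace $\sigma$ by $\sigma_1$ using (B), and $H_1$ by $\frac c2\sigma_1^2$ using \eqref{split}. This gives \eqref{I1}.

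To prove \eqref{I2}, test \eqref{M} with $\chi\xi$. The terms $\eps\rho w\otimes w:\nabla(\chi\xi)$ and $H\dv(\chi\xi)$ are of type (A). The term $\eps\sigma\chi w\cdot D\xi$ is of type (C), and the terms containing $\sigma_2$ are of type (B). By \eqref{commute},
\begin{align*}
\frac d{dt}\int\eps\chi\rho w\cdot\xi\simeq{}&\int\chi w\cdot\eps\varrho D\xi-\mathfrak a(\chi w,\xi)+\int f\cdot\xi\\
&+\int\chi\big(p'(\varrho)\sigma_1\dv\xi-\eps\rho(w\cdot\nabla v)\cdot\xi-\sigma_1a\cdot\xi\big).
\end{align*}
By \eqref{M'}, (C) and (D),
\begin{align*}
\int\chi w\cdot\eps\varrho D\xi\simeq{}&-\mathfrak a(\xi,\chi w)+\int p'(\varrho)\varsigma\dv(\chi w)\\
&+\int\big(f_\delta-\eps\rho\xi\cdot\nabla v-\varsigma a\big)\cdot\chi w.
\end{align*}
Next, test \eqref{C} with $\chi c\varsigma$. Equation \eqref{comp} gives
\begin{equation}\label{Dc}
Dc=-(\gamma-2)c\dv v+P'''(\varrho)G,
\end{equation}
and $\chi G=0$. Therefore, by \eqref{C'} and (B)--(D),
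\begin{align*}
\frac d{dt}\int\chi c\sigma\varsigma={}&\int\chi\sigma D(c\varsigma)+\int\rho w\cdot\nabla(\chi c\varsigma)\\
\simeq{}&\int c\chi\sigma_1\big(g_\delta-\dv(\varrho\xi)-(\gamma-1)\varsigma\dv v\big)\\
&+\int c\varsigma\big(g-\dv(\varrho\chi w)\big).
\end{align*}
Adding these relations and using
\begin{equation}\label{cancel}
p'(\varrho)\dv y-c\dv(\varrho y)=-y\cdot\nabla P'(\varrho),
\end{equation}
with $y=\xi$ and $y=\chi w$, we obtain \eqref{I2}.

Finally, \eqref{I3} follows by testing \eqref{C'} with $c\varsigma$ and \eqref{M'} with $\xi$, and using \eqref{Dc}, \eqref{cancel}, (C) and (D).

\emph{Step 3. Conclusion.} Write $z=z_1-z_2=(\Sigma,W)$. The combination \eqref{I1}$\,-\,$\eqref{I2}$\,+\,$\eqref{I3} reads
\begin{align*}
\frac{d\mathcal G}{dt}+\dd_\chi\preceq{}&-\mathcal B(z,z)+(\mathcal F-\mathcal F_\delta)(z)-(\gamma-1)\int\chi^2H_2\dv v\\
&+\int\frac G2\big(\eps|W|^2+P'''(\varrho)\Sigma^2\big).
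\end{align*}
Here $\mathcal G$ is the same combination of the three integrals on the left, so $\mathcal G(0)=0$. Set
$$\mathcal G_*=\int\Big(\frac\eps2\rho|W|^2+\frac c2\Sigma^2+\chi^2H_2\Big)dx\geq0.$$
By \eqref{basic}, \eqref{split} and \eqref{diff}, for a.e.\ $t$,
$$|\mathcal G-\mathcal G_*|\leq C\big(\eps\|\sigma\|_{3/2}\|\xi\|_6^2+\|\sigma_2\|_{6/5}\|\varsigma\|_6+\E^{9/8}\big)\lesssim\E^{9/8}.$$
Recall that $\rho=\varrho$ wherever $G\neq0$. The coercivity of $\mathfrak a$ and Young's inequality give
$$\frac{d\mathcal G}{dt}+\dd_\chi+\frac12\mathfrak a(W,W)\preceq k(t)\mathcal G_*+C\|f-f_\delta\|_{H^{-1}}^2+C\|g-g_\delta\|_2^2,$$
where $k=C(1+\|\nabla v\|_\infty+\|A\|_\infty^2+\|G\|_\infty)$. The integral of $k$ is bounded independently of $h$. By Gr\"onwall's inequality and \eqref{moll},
$$\sup_t\mathcal G_*+\|W\|_{L^2H^1}^2+\int\chi^2d\dd\lesssim\delta^2\E+\E^{9/8}.$$
Where $\chi=1$, we have $W=u-v^+$, and $H(\rho|\varrho^+)\leq C(\Sigma^2+H_2)$ by \eqref{Hsize}. This proves \eqref{gain}.
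\end{proof}

\subsection{A local regularity criterion}

\begin{proposition}\label{criterion}
There is $\eta_0>0$, depending only on $K,C_0,d,\gamma,\mu,\lambda$, with the following property. If $\mathscr N\leq\eta_0$, then on $B_{1/2}\times(0,T)$ we have $\rho\geq\bar\rho/2$, and $\rho$, $u$ and all their space derivatives are bounded.
\end{proposition}

\begin{proof}
Let $(\varrho^{(0)},v^{(0)})$ solve \eqref{comp} with $F=G=0$. It is a comparison flow of radius $R_0=1$. By Proposition \ref{smooth} and \eqref{Hsize}, its excess is at most $\E_0:=C\eta_0$. Define $\theta>0$ by $2C_*\theta^2=2^{-16N}$, and put
$$h_k=\frac{2^{-k}}{40},\quad R_{k+1}=R_k-5h_k,\quad\delta_k=\theta h_k^N,\quad\E_{k+1}=2^{-16N}h_k^N\E_k.$$
Then $R_k\geq\frac34$ and $\E_k\leq2^{-k(k-1)}\E_0$. Consequently, for every $m$,
\begin{equation}\label{sum}
\sum_{k\geq0}h_k^{-2}\delta_k^{1-m}\E_k^{1/2}\leq C_m\eta_0^{1/2}.
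\end{equation}
For small $\eta_0$ we have $\E_0^{1/8}\leq\delta_0^2$, and by induction $\E_k^{1/8}\leq\delta_k^2$ for all $k$. Thus
$$C_*h_k^{-N}\E_k^{1/8}\leq1,\qquad C_*h_k^{-N}\big(\delta_k^2+\E_k^{1/8}\big)\E_k\leq\E_{k+1}.$$
We can therefore apply Proposition \ref{improve} repeatedly. By \eqref{sum} with $m=3$, condition \eqref{small} holds at every step if $\eta_0$ is small. We obtain comparison flows $(\varrho^{(k)},v^{(k)})$ of radius $R_k$ and excess at most $\E_k$.

By \eqref{source} and \eqref{sum}, their sources converge in every $Y_m$. By Proposition \ref{smooth}, the flows converge in $X_1$ to a solution of \eqref{comp} which belongs to $L^\infty H^m$ for all $m$. Since $\E_k\to0$, \eqref{contain} shows that this solution equals $(\rho,u)$ on $B_{1/2}\times(0,T)$.
\end{proof}

\section{Proof of Theorem \ref{thm}}

We return to a suitable weak solution of \eqref{rho}--\eqref{mom}. We fix Borel representatives which are smooth on $\mathcal R$, with $\rho\in C([0,T];L^1)$.

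We use Ambrosio's superposition principle \cite[Theorem 3.4]{AC} in the following form. Let $(m_t)_{0\leq t\leq T}$ be a narrowly continuous family of finite nonnegative measures which solves $\partial_tm+\dv(\mathbf b\,m)=0$, where $\mathbf b$ is Borel and $\int_0^T\!\int|\mathbf b|\,dm_tdt<\infty$. Then there is a measure on absolutely continuous integral curves of $\mathbf b$ whose marginal at each time $t$ is $m_t$. The case of periodic variables follows by embedding the torus in a Euclidean space.

For small $r>0$, define
$$\omega_r(x,t)=1+\Big\|\frac{u(x+r\,\cdot\,,t)-u(x,t)}r\Big\|_{H^1(B_6)}^2+\int_{B_6}p(x+ry,t)^{4/3}dy.$$
By the continuity of translations and the convergence of difference quotients, $\omega_r\to\omega_0$ in $L^1_{loc}(\Omega\times[0,T])$. Here $\omega_0=1+c_1|\nabla u|^2+c_2p^{4/3}$, with constants $c_1,c_2$ depending on $d$.

\begin{proposition}\label{paths}
For every $T>0$, there is a finite measure $\mathbb P$ on integral curves $X$ of $u$ on $[0,T]$, with marginals $\rho(t)dx$. For $\mathbb P$-a.e.\ curve, there are $K<\infty$ and $r_j\to0$ such that:

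(i) $1/K\leq\rho(X(t),t)\leq K$ for $t=0$ and for a.e.\ $t$;

(ii) $\omega_0(X(\cdot),\cdot)\in L^1(0,T)$, and $\omega_{r_j}(X(\cdot),\cdot)$ converges to it in $L^1(0,T)$;

(iii) $\dd(\{(x,t):|x-X(t)|<6r_j,\ t\leq T\})\leq Kr_j^d$.
\end{proposition}

\begin{proof}
For $\beta\in C_c^\infty(\mathbb R)$, renormalization gives
$$\partial_t\big(\rho\beta(\log\rho)\big)+\dv\big(\rho\beta(\log\rho)u\big)=-\rho\beta'(\log\rho)\dv u.$$
Let $m_t$ be the image of $\rho(t)dx$ under $x\mapsto(x,\log\rho(x,t))$. The identity says that $m_t$ solves the continuity equation on $\Omega\times\mathbb R$ with field $(u,-\dv u)$. This field is integrable, because $\rho u\in L^\infty L^1$ and $\rho,\nabla u\in L^2L^2$. The superposition principle gives a measure $\mathbb P$ on continuous curves $(X,Z)$. For each $t$, we have $Z(t)=\log\rho(X(t),t)$ for $\mathbb P$-a.e.\ curve. Fubini's theorem gives (i).

Let $\Gamma_n$ be the set of curves with $|X|\leq n$ and $Z\leq\log n$ on $[0,T]$. These sets exhaust all curves. For every $t$ and every Borel $\psi\geq0$,
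$$\int_{\Gamma_n}\psi(X(t))\,d\mathbb P\leq n\int_{|x|\leq n}\psi\,dx.$$
Hence $\omega_r(X(t),t)\to\omega_0(X(t),t)$ in $L^1(\Gamma_n\times(0,T))$. A diagonal argument gives a sequence of radii along which (ii) holds almost everywhere. The same inequality yields
$$\int_{\Gamma_n}r^{-d}\dd(\{|x-X(t)|<6r,\ t\leq T\})\,d\mathbb P\leq Cn\,\dd(\{|x|\leq n+1,\ t\leq T\}).$$
By Fatou's lemma, (iii) holds along a subsequence depending on the curve, after increasing $K$.
\end{proof}

\begin{proposition}\label{continue}
Let $X$ satisfy (i)--(iii). There is $\eta>0$, depending only on $K,C_0,d,\gamma,\mu,\lambda$, with the following property. Suppose that $0\leq t_1<t_2\leq T$ and
$$\int_{t_1}^{t_2}\omega_0(X(t),t)\,dt<\eta.$$
Suppose also that either $(X(t_1),t_1)\in\mathcal R$, or $t_1=0$ and $X(0)\in U_0$. Then $(X(t),t)\in\mathcal R$ for $t_1\leq t<t_2$.
\end{proposition}

\begin{proof}
Put $\bar\rho=\rho(X(t_1),t_1)$, which lies in $[1/K,K]$ by (i) and continuity. Take $r=r_j$ small, and put $\eps=r^2$ and $\omega(t)=\omega_r(X(t),t)$. Then $\int_{t_1}^{t_2}\omega\leq\eta$.

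We may restart the equations and \eqref{LEI} at time $t_1$ near $X(t_1)$, with smooth initial values. Indeed, if $t_1>0$, the solution is smooth near $(X(t_1),t_1)$, and $J=0$ there by \eqref{defect} with $\ell\to0$. For $y\in B_6$, set
$$\hat\rho(y,t)=\rho(X(t)+ry,t),\qquad\hat u(y,t)=\frac{u(X(t)+ry,t)-X'(t)}r,\qquad\hat p=p(\hat\rho).$$
Let $\hat\dd$ and $\hat J$ be the images of $r^{-d}\dd$ and $r^{-d-1}J$ in the variables $(y,t)$. Condition \eqref{defect} is invariant under this change, and $\partial_t\hat\rho+\dv(\hat\rho\hat u)=0$.

\emph{Step 1. Vacuum and mass.} Take a smooth $\beta\geq0$ with $\beta=1$ on $[0,\bar\rho/4]$ and $\beta=0$ on $[\bar\rho/2,\infty)$. For small $r$, we have $\beta(\hat\rho)=0$ at time $t_1$. Test the renormalized equation for $\beta(\hat\rho)$ with a cutoff in $B_6$ which equals one on $B_5$. This gives
$$|\{y\in B_5:\hat\rho(y,t)\leq\bar\rho/4\}|\leq C\int_{t_1}^{t_2}\|\hat u\|_{H^1(B_6)}dt\leq C\eta.$$
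By \eqref{defect} and (iii),
\begin{equation}\label{Jsmall}
|\hat J|(\overline{B_4}\times[t_1,t_2))\leq C\eta^{1/3}.
\end{equation}
Fix $\psi\in C_c^\infty(B_4)$ with $0\leq\psi\leq1$ and $\psi=1$ on $B_3$. Put $\phi=\psi^6$ and $M(t)=\int\hat\rho\phi\,dy$. Since $\hat\rho^2\leq1+\hat p^{4/3}$,
$$|M'|=\Big|\int\hat\rho\hat u\cdot\nabla\phi\,dy\Big|\leq C\omega.$$
Hence $M\geq1/C$ on $[t_1,t_2]$ if $\eta$ is small.

\emph{Step 2. Energy relative to the mean velocity.} Define
$$U(t)=\frac1M\int(\rho u)(X(t)+ry,t)\phi(y)\,dy,\qquad z=\frac{U-X'}r=\frac1M\int\hat\rho\hat u\phi\,dy,$$
and put $\hat w=\hat u-z$. Then $\int\hat\rho\hat w\phi\,dy=0$. By the momentum equation, $U$ is absolutely continuous and
\begin{equation}\label{accel}
MrU'=\int\big(\eps\hat\rho\hat w(\hat u\cdot\nabla\phi)+\hat p\nabla\phi-\mathbb S(\hat u)\nabla\phi\big)dy.
\end{equation}
Let $\hat e=\frac\eps2\hat\rho|\hat w|^2+H(\hat\rho|\bar\rho)$ and $\mathcal A(t)=\int\hat e\phi\,dy$. Form the relative energy inequality with respect to $(\bar\rho,U(t))$, as in \eqref{E}, and test it with $\phi$. The term containing $U'$ vanishes, because $\int\hat\rho\hat w\phi\,dy=0$. Using \eqref{Jsmall}, we obtain for a.e.\ $t$
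\begin{multline}\label{A}
\mathcal A(t)+\hat\dd(B_3\times[t_1,t))\leq\mathcal A(t_1)+C\eta^{1/3}\\
+\int_{t_1}^t\!\int\big(\hat e\hat u+(\hat p-p(\bar\rho))\hat w-\hat w\cdot\mathbb S(\hat u)\big)\cdot\nabla\phi\,dyds.
\end{multline}

In the following estimates, norms are taken on $B_4$. Since $4\gamma>6$,
$$\|\hat\rho\psi^4\|_\gamma^\gamma\leq\int\hat p\phi\,dy\leq C(1+\mathcal A),$$
and therefore $|z|+\|\hat w\|_{H^1}\leq C(1+\mathcal A)\omega^{1/2}$. Also, $|\nabla\phi|\leq C\psi^5$. By \eqref{q} and \eqref{interp},
\begin{align*}
\eps\int\hat\rho|\hat w|^2|\hat u|\psi^5dy&\leq C\mathcal A^{1/2}\|\hat\rho\psi^4\|_\gamma^{1/2}\|\hat w\|_q\|\hat u\|_q\leq C(1+\mathcal A)^2\omega,\\
\|\hat p\psi^5\|_{6/5}&\leq C(1+\mathcal A)^{1/3}\omega^{1/2}.
\end{align*}
The space integral in \eqref{A} is thus at most $C(1+\mathcal A)^2\omega$. Moreover, $\mathcal A(t_1)=O(r^2)$. For small $\eta$ and $r$, a continuity argument applied to the resulting integral inequality gives
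$$\sup_t\mathcal A+\hat\dd(B_3\times[t_1,t_2))\leq C\eta^{1/3}.$$
The first term on the right of \eqref{accel} is at most $C\mathcal A^{1/2}\|\hat\rho\psi^4\|_\gamma^{1/2}\|\hat u\|_6$. We conclude that
\begin{equation}\label{zb}
|z|+|rU'|\leq C\omega^{1/2}.
\end{equation}

\emph{Step 3. Change of frame.} Let $Y(t)=X(t_1)+\int_{t_1}^tU\,ds$. By \eqref{zb}, $|Y-X|\leq C\eta r\leq r/4$. Define
$$\tilde\rho(y,t)=\rho(Y(t)+ry,t),\qquad\tilde u(y,t)=\frac{u(Y(t)+ry,t)-U(t)}r.$$
This pair is a suitable weak solution of \eqref{scaled} on $B_2\times[t_1,t_2)$, with $b=rU'$ and the same constant $C_0$. Its energy inequality is \eqref{LEI}, minus $U$ times \eqref{mom}, plus $\frac12|U|^2$ times \eqref{rho}, written in the new variables. Its initial values are smooth and satisfy
$$\|\tilde\rho(t_1)-\bar\rho\|_{H^3(B_2)}+\sqrt\eps\|\tilde u(t_1)\|_{H^3(B_2)}=O(r).$$
By Step 2, $\mathscr N\leq C\eta^{1/3}+O(r^2)$. We choose first $\eta$ and then $r$ so that $\mathscr N\leq\eta_0$.

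By Proposition \ref{criterion}, on the set $\{|x-Y(t)|<r/2,\ t_1<t<t_2\}$ the density is bounded below, and $(\rho,u)$ and all its space derivatives are bounded. Equations \eqref{rho}--\eqref{mom} then bound all time derivatives as well. Since $|X-Y|\leq r/4$, the claim follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm}}]
Apply Proposition \ref{paths} on $[0,T+1]$. Let $X$ satisfy (i)--(iii), with $X(0)\in U_0$. By (ii), there is $\tau\in(0,1)$ such that the integral of $\omega_0(X(t),t)$ over any interval of length $\tau$ is less than $\eta$. Apply Proposition \ref{continue} successively with $t_1=0,\tau/2,\tau,\dots$ and $t_2=t_1+\tau$. It follows that $(X(t),t)\in\mathcal R$ for all $t\in[0,T]$. In particular, $X$ is a classical trajectory.

Let $U_T$ be the set of $a\in U_0$ whose classical trajectory exists in $\mathcal R$ on $[0,T]$. It is open, by continuous dependence on $a$. The initial marginal of $\mathbb P$ is $\rho_0dx$, and $\rho_0>0$ on $U_0$. Hence $|U_0\setminus U_T|=0$.

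For $t\leq T$, the map $X(\cdot,t)$ is a diffeomorphism of $U_T$ onto its image, and $\rho(X,t)\det\nabla_aX=\rho_0$. Therefore
$$\int_{X(U_T,t)}\rho(x,t)\,dx=\int_{U_0}\rho_0\,dx.$$
Since the total mass is conserved, this proves \eqref{nomass}.
\end{proof}

\section{Proof of Theorem \ref{thmex}}

We use the approximation scheme of \cite{FNP} (see also \cite[Chapter 7]{NS}), which applies on the torus, and add two terms to it. The first is a hyperviscosity, which makes a local energy identity available, as in \cite{BdV}. The second is a damping, which controls the pressure flux while the artificial diffusion is removed.

\begin{proof}[\textbf{Proof of Theorem \ref{thmex}}]
\emph{Step 1. Approximate solutions.} Fix $\beta>\max\{4,\gamma\}$ and $k=\beta+2$. For $\alpha,\delta,\nu\in(0,1)$, put $p_\delta=\rho^\gamma+\delta\rho^\beta$ and $P_\delta=P+\delta\rho^\beta/(\beta-1)$. Consider
\begin{gather*}
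\partial_t\rho+\dv(\rho u)=\alpha\Delta\rho,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\alpha\nabla\rho\cdot\nabla u-Lu+\nabla p_\delta=\nu\Delta^3u-\delta|u|^{k-2}u.
\end{gather*}
Choose smooth initial data, depending only on $\delta$, with $\rho_{0,\delta}>0$. We require that, as $\delta\to0$, $\rho_{0,\delta}\to\rho_0$ in $L^\gamma$, $\delta\rho_{0,\delta}^\beta\to0$ in $L^1$, and $\sqrt{\rho_{0,\delta}}u_{0,\delta}\to\sqrt{\rho_0}u_0$ in $L^2$.

For the Galerkin approximations, the energy identity bounds $E_\delta=\frac12\rho|u|^2+P_\delta$ in $L^\infty L^1$, $u$ in $L^2H^1$, $\sqrt\nu u$ in $L^2H^3$, and $\delta^{1/k}u$ in $L^kL^k$. For fixed parameters, $\dv u$ is thus bounded in $L^1L^\infty$. The maximum principle bounds $\rho$ above and away from zero. Testing the first equation with $-\Delta\rho$ bounds $\rho$ in $L^\infty H^1\cap L^2H^2$. Testing the second with $\partial_tu$ then bounds $u$ in $L^\infty H^3\cap H^1L^2$. The limit is a global strong solution, and it satisfies
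\begin{multline}\label{approx}
\partial_tE_\delta+\dv\big((E_\delta+p_\delta)u-u\cdot\mathbb S(u)\big)+\mathbb S(u):\nabla u\\
\leq\nu u\cdot\Delta^3u+\alpha\Delta P_\delta-\tfrac\alpha2\dv(|u|^2\nabla\rho).
\end{multline}
Test the right side with $\varphi\geq0$ supported in $\{t\leq T\}$, and integrate by parts. The result is at most
\begin{multline*}
C\|\varphi\|_{C^3}\Big(\nu\|u\|_{L^2H^3}\|u\|_{L^2H^2}+\alpha\|P_\delta\|_{L^1L^1}+\alpha\|\rho\|_{L^\infty L^3}\|u\|_{L^2H^1}^2\Big)\\
\leq C_{\delta,T}\|\varphi\|_{C^3}(\nu^{1/4}+\alpha).
\end{multline*}

\emph{Step 2. Passage to the limit.} Let $\nu\to0$, $\alpha\to0$ and $\delta\to0$, in this order. The hyperviscous term tends to zero in $L^2H^{-3}$, and the first limit is the same as the Galerkin limit in \cite{FNP}. The damping term is $O(\delta^{1/k})$ in $L^{k'}L^{k'}$. We treat its weak limits as an external force. This force does not affect the pressure estimates or the effective flux identities of \cite{FNP}. Indeed, the test functions used there are inverse divergences of $\rho$ in the second limit, and of small powers or truncations of $\rho$ in the third. They are uniformly bounded, and those used in the flux identities converge uniformly.

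The compactness results of \cite{FNP} therefore apply. In each limit, along a subsequence, $\rho$ converges a.e., $u$ converges weakly in $L^2H^1$, and $\rho u$ and $\rho u\otimes u$ converge in distributions. In the first two limits, $\rho$ is bounded in $L^{\beta+1}L^{\beta+1}$. The final limit is a renormalized finite energy weak solution of \eqref{rho}--\eqref{mom}.

We now check that the inviscid flux in \eqref{approx} converges in each limit. The convergence of $\iint\rho|u|^2$ shows that $\sqrt\rho u$ converges strongly in $L^2L^2$. Moreover, $\rho|u|^2$ is bounded in $L^\infty L^1\cap L^1L^m$, where $\frac1m=\frac1\gamma+\frac2q<1-\frac2q$. By interpolation, it converges strongly in $L^2L^{q'}$. Hence $\rho|u|^2u$ converges in distributions.

In the first two limits, $p_\delta$ and $P_\delta$ converge strongly in $L^{k'}L^{k'}$, because $k'<1+1/\beta$. Since $u$ converges weakly in $L^kL^k$, the pressure flux converges.

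For the last limit, choose $\vartheta>\frac13$ so close to $\frac13$ that
$$\vartheta\leq\tfrac12,\qquad\tfrac1\gamma+\tfrac2q+\vartheta\leq1,\qquad W^{1,1/\vartheta}\subset L^k.$$
At this stage $\alpha=0$, and the continuity equation is renormalized. Test the momentum equation with $V=-\nabla(1-\Delta)^{-1}B(\rho)$, where $B$ is a truncation of $(1+p_\delta)^\vartheta$. As in Proposition \ref{flux}, $V$ is bounded in $L^\infty W^{1,1/\vartheta}$, and $\partial_tV$ and $u\cdot\nabla V$ are bounded in $L^2L^l$ with $\frac1l=\vartheta+\frac1q$. Also, $\dv V-B$ is bounded in $L^\infty L^\infty$. Thus $\iint p_\delta B\leq C_T$, uniformly in $\delta$ and in the truncation, so that
$$\iint p_\delta^{1+\vartheta}\leq C_T.$$
Consequently, $p_\delta\to p$ and $P_\delta\to P$ in $L^{4/3}L^{4/3}$. By \eqref{interp}, they also converge in $L^2L^{6/5}$. The pressure flux therefore converges, and (a) of Definition \ref{def} holds.

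\emph{Step 3. The defects.} By a diagonal argument, we select a single sequence $(\rho_n,u_n)$ of the strong solutions of Step 1 with the following properties on every bounded time interval:
$$\rho_n\to\rho,\quad\sqrt{\rho_n}u_n\to\sqrt\rho u\quad\text{in }L^2L^2,\qquad u_n\rightharpoonup u\quad\text{in }L^2H^1;$$
the energy densities and the inviscid fluxes converge in distributions; and the error bound for \eqref{approx} tends to zero.

In fact, $\rho_n\to\rho$ in $C([0,T];L^1)$. Indeed, the continuity equation gives weak convergence in $L^\gamma$, uniformly in time. Moreover,
$$\int(\rho_n\log\rho_n)(t)\leq\int(\rho_n\log\rho_n)(0)-\int_0^t\!\!\int\rho_n\dv u_n,$$
and the right side converges uniformly to $\int(\rho\log\rho)(t)$. Strict convexity gives the assertion.

Put $w_n=u_n-u$, so that $\iint\rho_n|w_n|^2\to0$. Along a subsequence, define $\dd$ and $J$ as the weak limits, in the sense of measures, of $\mathbb S(w_n):\nabla w_n$ and $-w_n\cdot\mathbb S(w_n)$. Passing to the limit in \eqref{approx} gives \eqref{LEI}.

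It remains to verify (c). Let $\ell,\kappa,\mathcal K,\mathcal O$ be as in that condition. Choose a compact neighborhood $\mathcal K'$ of $\mathcal K$ whose closed spatial $2\ell$-neighborhood $\mathcal K''$ lies in $\mathcal O$. Let $\mathsf B$ be a ball of radius $\ell$ in a time slice of $\mathcal K''$. Since $|\mathsf B|>3\ell^d$, the convergence in $C([0,T];L^1)$ shows that $\rho_n>\kappa/2$ on at least half of $\mathsf B$. This holds for all large $n$, uniformly in $\mathsf B$ and for a.e.\ time. By Poincar\'e's inequality,
$$\int_{\mathsf B}|w_n|^2\leq C\ell^2\int_{\mathsf B}|\nabla w_n|^2+\frac C\kappa\int_{\mathsf B}\rho_n|w_n|^2.$$
Integrate over all centers within distance $\ell$ of the slice of $\mathcal K'$, and then over time. We obtain
$$\limsup_{n\to\infty}\iint_{\mathcal K'}|w_n|^2\leq C\ell^2\limsup_{n\to\infty}\iint_{\mathcal K''}|\nabla w_n|^2\leq C\ell^2\dd(\mathcal O).$$
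The Cauchy--Schwarz inequality now gives \eqref{defect}, with $C_0$ depending only on $d,\mu,\lambda$.
\end{proof}

\end{document}
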